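\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\T}{\mathcal{T}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\re}{Re}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

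\title[Coverings of random 3-manifolds]{The first homology of finite coverings of random 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the first homology of the finite coverings of a random Heegaard splitting of fixed genus $g\geq 2$ and word length $n$. For $a<1/3$, we show that with probability tending to one, all coverings of degree at most $(\log n)^a$ are rational homology spheres. This solves a problem of Dunfield and Thurston for every genus and every covering group. If a covering $M'$ of bounded degree unwraps most short curves, then moreover $\log|H_1(M',\Z)|/\vol(M')$ is close to $1/6\pi$. The proof uses two identities for the $L^2$-Hodge structures of a quasi-Fuchsian manifold.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The first homology group of a closed oriented 3-manifold $M$ has the form
\[H_1(M,\Z)=\Z^{b_1(M)}\oplus \Tor(M)\]
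with a finite group $\Tor(M)$. If $b_1(M)=0$ then $M$ is called a \emph{rational homology sphere}.

For hyperbolic $M$ one would like to know how the two summands behave under finite coverings. Agol \cite{A13} proved that some finite covering fibers over the circle and hence has positive first Betti number. For the torsion, L\^e \cite{L18} established the bound
\[\limsup_{i\to\infty}\frac{\log|\Tor(M_i)|}{\vol(M_i)}\leq \frac{1}{6\pi}\]
for all sequences of coverings $M_i\to M$ which converge to $\HH^3$ in the sense of Benjamini and Schramm. Conjectures of Bergeron and Venkatesh \cite{BV13}, L\^e \cite{L18} and L\"uck \cite{Lu13} predict equality for suitable sequences. If the manifolds $M_i$ are not required to cover a fixed manifold, then convergence to $\HH^3$ does not determine the torsion. It may be trivial \cite{BD15}, and it may grow superexponentially \cite{BGS}.

Here we look at these questions for the random 3-manifolds of Dunfield and Thurston \cite{DT06}. Let $S$ be a closed oriented surface of genus $g\geq 2$ which bounds a handlebody $V$. Let $\mu$ be a symmetric probability measure on the mapping class group $\Mod(S)$ whose support is a finite generating set. The \emph{random Heegaard splitting} $M_n$ is obtained by gluing two copies of $V$ with a product of $n$ independent $\mu$-distributed mapping classes. It is hyperbolic with probability tending to one \cite{M10}.

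Dunfield and Thurston introduced this model as an approach to the virtual Haken conjecture. In Section 9 of \cite{DT06} they took up the problem of finding the probability that $M_n$ has a covering with a given finite deck group and with $b_1>0$. They showed that it tends to zero if $g=2$ and the group is abelian. Rivin \cite{R14} extended this to solvable groups. Sawin and Wood \cite{SW24} treated all finite groups, but in the limit in which first $n$ and then the genus tends to infinity. Our first result solves the problem for each fixed genus, and it allows the degree to grow.

\begin{thm}\label{thm1}
Let $g\geq 2$ and $a<1/3$. With probability tending to one as $n\to\infty$, every connected covering of $M_n$ of degree at most $(\log n)^a$ is a rational homology sphere.
\end{thm}

The volume of $M_n$ grows linearly in $n$ \cite{V21}. Thus for a random 3-manifold $M$, the covering in Agol's theorem has degree at least $(\log\vol(M))^a$.

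It remains to find the order of these finite homology groups. It is known to be exponential in $n$ for $M_n$ itself \cite{Ko08}. Cyclic towers over random manifolds with positive Betti number are treated in \cite{B18}. To compare the order with the volume we need a condition which plays the role of convergence to $\HH^3$.

Fix a finite generating set of $\Pi=\pi_1(S)$. A connected finite covering of $M_n$ restricts to a connected covering of $S$, so it defines a subgroup of finite index in $\Pi$. This subgroup has a finite orbit $\cO$ under the orientation preserving automorphisms of $\Pi$. We call the orbit, and the covering, \emph{$r$-deep} if each nontrivial element of $\Pi$ of word length at most $r$ lies in at most $|\cO|/r$ of the groups in $\cO$. If we view $M_n$ as a chain of $n$ copies of $S\times[0,1]$ between two handlebodies, then the restrictions of the covering to the levels of the chain equidistribute in $\cO$. The condition therefore says that a short loop on a typical level has few closed lifts.

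\begin{thm}\label{thm2}
Let $g\geq 2$.
\begin{enumerate}
\item For every $\epsilon>0$ there is a number $r=r(g,\mu,\epsilon)$ such that the following holds for every $d$. With probability tending to one as $n\to\infty$, each $r$-deep covering $M'\to M_n$ of degree at most $d$ satisfies
\[\Bigl|\frac{\log|H_1(M',\Z)|}{\vol(M')}-\frac{1}{6\pi}\Bigr|\leq\epsilon.\]
\item For every $r$ there is some $d$ such that for large $n$, the probability that $M_n$ has a regular $r$-deep covering of degree $d$ is bounded away from zero.
\end{enumerate}
\end{thm}

The growth rates of volume and torsion both depend on $\mu$, but the limit of their ratio does not. The limit $n\to\infty$ is taken first, so the theorem does not decide the conjectures for a fixed manifold. We also do not know whether the probability in part (2) tends to one with $d$.

Our approach comes from the work of Baik, Gekhtman and Hamenst\"adt \cite{BGH} on the smallest eigenvalue of a mapping torus. They observed that a typical or random Teichm\"uller geodesic runs through prescribed pieces for a definite proportion of time, and that these pieces control the spectrum whatever happens between them. In particular, thick pieces support a function which passes from one end of the manifold to the other with small energy. We use prescribed pieces to bring Lagrangian subspaces of the homology of a covering into general position. That such pieces can be chosen independently of the covering is deduced from functions of small energy, by means of the following result.

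Let $\cH$ be the reduced first $L^2$-cohomology of the universal covering of $S$, with complex coefficients, and let $\tr_\Pi$ denote the von Neumann trace. A point $X$ in Teichm\"uller space $\T(S)$ defines a splitting $\cH=\cH^{1,0}_X\oplus\cH^{0,1}_X$. For a second point $Y$, the space $\cH^{0,1}_X$ is the graph of a strict contraction $Z:\cH_Y^{0,1}\to\cH_Y^{1,0}$. Define an operator $s=s(X,Y)\geq 0$ by $\tanh^2 s=Z^*Z$. Let $Q(X,Y)$ be the quasi-Fuchsian manifold with conformal boundary $\overline X\cup Y$, and let $V_R(X,Y)$ be its renormalized volume, normalized to vanish for $X=Y$.

\begin{thm}\label{thm3}
Let $u$ be the bounded harmonic function on $Q(X,Y)$ with boundary values $0$ on $\overline X$ and $1$ on $Y$. Then
\[\tr_\Pi\log\cosh s=\frac{V_R(X,Y)}{6\pi}
\quad\text{and}\quad
\tr_\Pi\frac{1}{\cosh^2 s}=\frac{1}{2\pi}\int_{Q(X,Y)}|\nabla u|^2.\]
\end{thm}

The operator $Z$ is the classical operator of Grunsky and Schiffer \cite{BS51}. The first identity is an equivariant version of the formula of Takhtajan and Teo \cite{TT06} for its Fredholm determinant, and our proof follows their variational method. A closely related formula for period matrices is contained in \cite{MT08}. The second identity is modeled on Douglas's formula for the Dirichlet integral and on Landauer's formula for the conductance of a wire.

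Section \ref{coverings} expresses the homology of a covering by a pair of Lagrangian subspaces and shows that Dehn twists make such a pair transverse. Theorem \ref{thm1} is deduced in Section \ref{betti} by reduction modulo a prime. Section \ref{quasi} contains the proof of Theorem \ref{thm3}. In Section \ref{typical} we construct the prescribed pieces from typical segments in a Teichm\"uller disc, and in Section \ref{random} we apply them to the random walk and obtain Theorem \ref{thm2}.

\section{Coverings of Heegaard splittings}\label{coverings}

In this section we set up notation and establish the transversality statement on which Theorem \ref{thm1} is based. Throughout, $c,C$ denote positive constants which only depend on $g$, on $\mu$ and on choices made once and for all. Their values may change from line to line.

Let $\Gamma$ be the group of orientation preserving automorphisms of $\Pi$. It is the mapping class group of $S$ with a base point, and it is generated by Dehn twists about nonseparating curves. Distribute the mass of each point of the support of $\mu$ among finitely many of its lifts to $\Gamma$, and symmetrize. If enough lifts are used, we obtain a symmetric measure which projects to $\mu$ and whose finite support generates $\Gamma$. We denote it again by $\mu$, and word length in $\Gamma$ refers to its support. Let $\phi_n$ be the random walk which multiplies by independent $\mu$-distributed elements from the left. If $K$ is the kernel of $\Pi\to\pi_1(V)$, then $\pi_1(M_n)=\Pi/K\phi_n(K)$.

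Fix a degree $d$. The number of subgroups of $\Pi$ of index $d$ is at most
\[\nu=(d!)^{2g}.\]
Such a subgroup $x$ defines a covering surface $S_x$ of genus $h=d(g-1)+1\leq gd$. Let $H_x=H_1(S_x,\Z)$, with intersection form $\langle\ ,\ \rangle$, and identify $\bigwedge^{2h}H_x$ with $\Z$. Each $\phi\in\Gamma$ induces a symplectic isomorphism $\phi:H_x\to H_{\phi x}$. Let $\Gamma_x$ be the stabilizer of $x$. It has a symmetric generating set of at most $C\nu$ elements of word length at most $2\nu$, the \emph{Schreier generators}.

A point $X\in\T(S)$ lifts to a complex structure on $S_x$. It defines the \emph{Hodge norm} $\|\ \|_X$ on $H_x\otimes\R=H^1(S_x,\R)$ and on its exterior powers. This norm admits an orthonormal symplectic basis, and
\begin{equation}\label{lipschitz}
\|\phi\xi\|_{\phi X}=\|\xi\|_X,\qquad \|\xi\|_Y\leq e^{d_\T(X,Y)}\|\xi\|_X\qquad(\xi\in H_x\otimes\R),
\end{equation}
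where $d_\T$ is the Teichm\"uller distance. We fix $o\in\T(S)$ and write $\|\ \|=\|\ \|_o$.

Call $x$ \emph{bounding} if $K\subset x$. Then $S_x$ bounds a handlebody which covers $V$. Choose $g$ disjoint meridians of $V$ whose discs cut $V$ into a ball. They have $gd$ closed lifts to $S_x$. These lifts generate the Lagrangian sublattice $L_x\subset H_x$ of all classes which vanish in the handlebody. Any $h$ homologically independent lifts form a cut system and hence a basis of $L_x$. Their exterior product $\lambda_x$ is therefore well defined up to sign. Each lift has a collar of fixed modulus, and so $\|\lambda_x\|\leq C^h$.

Pointed connected coverings $M'\to M_n$ of degree $d$ correspond to the bounding subgroups $x$ for which $y=\phi_nx$ is bounding as well. We have $H_1(M',\Z)=H_y/(L_y+\phi_nL_x)$ and thus
\begin{equation}\label{order}
|H_1(M',\Z)|=|\lambda_{\phi_nx}\wedge\phi_n\lambda_x|,
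\end{equation}
where the value zero on the right hand side means that $b_1(M')>0$.

A Dehn twist about a meridian acts trivially on $\Pi/K$, so it fixes each bounding $x$. Let $T\in\Gamma$ be the product of the twists about the $g$ chosen meridians. With the appropriate direction of twisting, $T^t$ acts on $H_x$ as $1+tN_x$, where
\[N_x\xi=\sum_\zeta\langle \zeta,\xi\rangle \zeta\]
and $\zeta$ runs over the $gd$ lifts. Hence $\langle N_x\xi,\xi\rangle\geq 0$ for all $\xi\in H_x\otimes\R$, with equality only for $\xi\in L_x\otimes\R$. The Cauchy--Binet formula gives
\begin{equation}\label{rankone}
\bigl({\textstyle\bigwedge^h}N_x\bigr)w=\pm\kappa_x(\lambda_x\wedge w)\lambda_x\qquad\bigl(w\in{\textstyle\bigwedge^h}H_x\bigr).
\end{equation}
Here $\kappa_x$ is the number of independent sets of $h$ lifts, so that $1\leq\kappa_x\leq 2^{gd}$.

The next lemma uses semisimplicity of monodromy to control the span of lifted curves. For related uses of Hodge theory see \cite{BPS}.

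\begin{lemma}\label{span}
For a bounding subgroup $x$ there are $k\leq h+1$ elements $\gamma_1,\dots,\gamma_k\in\Gamma_x$ of word length at most $2\nu h$ such that the lattices $\gamma_iL_x$ span $H_x\otimes\Q$.
\end{lemma}
\begin{proof}
A subgroup of finite index in $\Gamma_x$ acts on $H_x$ as the monodromy of a smooth projective family of curves over a smooth quasi-projective variety, namely over a finite covering of the moduli space of pointed curves. By Deligne's theorem (4.2.6 of \cite{D71}), such a representation is semisimple. Then the $\Gamma_x$-module $H_x\otimes\Q$ is semisimple as well.

Let $U$ be the span of all $\gamma L_x$ with $\gamma\in\Gamma_x$, and let $U'$ be an invariant complement. Since $N_x=T-1$, we have $N_xU'\subset U'\cap U=0$. Thus $U'\subset\ker N_x\subset U$, and therefore $U'=0$.

Now let $U_j$ be the span of the images of $L_x$ under all products of at most $j$ Schreier generators. The dimension of $U_j$ starts at $h$ and increases strictly until $U_j=U$. Hence $U_h=U$, and $h+1$ of these images suffice to span.
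\end{proof}

For these elements and for $t\in\Z$ put
\[A(t)=(\gamma_1T^t\gamma_1^{-1})\cdots(\gamma_kT^t\gamma_k^{-1})\in\Gamma_x.\]

\begin{lemma}\label{transverse}
Let $\Lambda\subset H_x\otimes\R$ be any Lagrangian subspace. Then $A(t)L_x$ is transverse to $\Lambda$ for all but at most $h(h+1)$ integers $t$.
\end{lemma}
\begin{proof}
Write $N_i=\gamma_iN_x\gamma_i^{-1}$. The matrix $A(t)=\prod(1+tN_i)$ makes sense for real $t$. Transversality fails at the zeros of a polynomial in $t$ of degree at most $kh$, and we have to show that this polynomial is not zero.

Otherwise there are nonzero numbers $t_j\to 0$ and unit vectors $\xi_j\in L_x\otimes\R$ with $A(t_j)\xi_j\in\Lambda$. We may assume that $\xi_j\to\xi$. Then $\xi$ lies in both Lagrangian subspaces, and
\[0=t_j^{-1}\langle A(t_j)\xi_j-\xi_j,\xi\rangle\longrightarrow\sum_i\langle N_i\xi,\xi\rangle.\]
All summands are nonnegative, so $\xi$ lies in each space $\gamma_iL_x\otimes\R$. It is then symplectically orthogonal to their span. Lemma \ref{span} gives $\xi=0$, a contradiction.
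\end{proof}

\section{Betti numbers}\label{betti}

We now pass from the existence of transverse positions to an estimate for their probability, and we prove Theorem \ref{thm1}. The counting is done with the following lemma.

\begin{lemma}\label{zeros}
Let $u_i$ be a family of homomorphisms from the additive group to ${\rm GL}_m$ whose matrix entries are polynomials over $\F_p$ of degree at most $k$. Let $G$ be the group generated by all $u_i(\overline\F_p)$, and let $G_p$ be the group generated by all $u_i(\F_p)$. If a polynomial $f$ of degree at most $e$ in the matrix entries does not vanish identically on $G$, then it vanishes on at most a proportion $ekm^2/p$ of $G_p$.
\end{lemma}
\begin{proof}
Consider product maps $\Psi(t)=u_{i_1}(t_1)\cdots u_{i_q}(t_q)$. The Zariski closure of the image of $\Psi$ is irreducible. If it is not stable under right multiplication by all $u_i$, then a further factor increases its dimension. Hence for some $q\leq m^2$ the image is dense in the closure of $G$.

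For each $\gamma\in G_p$, the polynomial $t\mapsto f(\Psi(t)\gamma)$ is then nonzero, and its degree is at most $ekq$. By the Schwartz--Zippel lemma, it vanishes on at most a proportion $ekq/p$ of $\F_p^q$. If $\gamma\in G_p$ and $t\in\F_p^q$ are independent and uniformly distributed, then $\Psi(t)\gamma$ is uniformly distributed in $G_p$. The lemma follows.
\end{proof}

Let $\cO$ be a $\Gamma$-orbit of subgroups of index $d$ which contains a bounding subgroup. For $x\in\cO$ put
\[\cL_x=\{\pm\phi\lambda_y\mid y\text{ bounding},\ \phi\in\Gamma,\ \phi y=x\}\subset{\textstyle\bigwedge^h}H_x.\]
Each $\lambda=\pm\phi\lambda_y$ comes with a nilpotent map $N=\phi N_y\phi^{-1}$, and for $t\in\Z$ the map $1+tN$ is induced by an element of $\Gamma_x$.

\begin{definition}
For a prime $p$, join $\lambda,\lambda'\in\cL_x$ by an edge if $p$ does not divide $\lambda\wedge\lambda'$. We call $p$ \emph{good} for $\cO$ if $p>2^{gd}$ and if this graph is connected.
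\end{definition}

This condition does not depend on the choice of $x\in\cO$.

\begin{lemma}\label{good}
All but at most $2^{gd}+C\nu^2h^4$ primes are good for $\cO$.
\end{lemma}
\begin{proof}
Take $x$ bounding. For each bounding $y\in\cO$ choose $\psi_y\in\Gamma$ of word length at most $\nu$ with $\psi_yy=x$. Let $\mathcal E\subset\cL_x$ consist of the vectors $\psi_y\lambda_y$ and of the images of $\lambda_x$ under the Schreier generators. Then $|\mathcal E|\leq C\nu$.

For each $\lambda\in\mathcal E$, Lemma \ref{transverse} provides an integer $0\leq t\leq 2h(h+1)$ such that the integers
\[A(t)\lambda_x\wedge\lambda_x\quad\text{and}\quad A(t)\lambda_x\wedge\lambda\]
are both nonzero. The word length of $A(t)$ is at most $C\nu h^3$. By (\ref{lipschitz}), the absolute values of these integers are at most $\exp(C\nu h^4)$. Altogether they have at most $C\nu^2h^4$ prime divisors.

For any other prime, the component of $\lambda_x$ in the graph contains $\pm\mathcal E$. This component is then invariant under $\Gamma_x$, and it meets each $\Gamma_x$-orbit in $\cL_x$. Hence it is the whole graph.
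\end{proof}

\begin{proposition}\label{modp}
Let $p$ be good for $\cO$, let $x\in\cO$ and put $\Sigma=\nu p^{4h^2}$. Let $w\in\bigwedge^hH_x\otimes\F_p$ be such that $\lambda\wedge w\neq 0$ for some $\lambda\in\cL_x$. Then
\[\PP\bigl(\phi_nx\text{ is bounding and }\lambda_{\phi_nx}\wedge\phi_nw=0\bigr)\leq\frac{8h^3}{p}+C\,\Sigma\, e^{-cn/\Sigma^2}.\]
\end{proposition}
\begin{proof}
Let $G$ and $G_p$ be as in Lemma \ref{zeros} for the one-parameter groups $1+tN$ attached to the elements of $\cL_x$. Then $G_p$ is contained in the image $\overline\Gamma_x$ of $\Gamma_x$ in ${\rm GL}(H_x\otimes\F_p)$.

Let $\gamma\in\overline\Gamma_x$. The vector $\gamma w$ satisfies the same hypothesis as $w$. The span $W$ of $G\gamma w$ over $\overline\F_p$ is invariant under each coefficient of the polynomial $\bigwedge^h(1+tN)$, in particular under $\bigwedge^hN$. Since $p>2^{gd}$, formula (\ref{rankone}) shows that $W$ contains each $\lambda\in\cL_x$ with $\lambda\wedge W\neq 0$. The graph is connected, so $W$ contains the reduction of all of $\cL_x$. Each $\lambda'\in\cL_x$ has a neighbor, and therefore the function
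\[u\mapsto\lambda'\wedge u\gamma w\]
does not vanish identically on $G$. Its degree is $h$. We apply Lemma \ref{zeros} to each coset $G_p\gamma$ and find that $\lambda'\wedge\gamma w=0$ for at most a proportion $4h^3/p$ of all $\gamma\in\overline\Gamma_x$.

Associate to $\phi\in\Gamma$ the \emph{state} which consists of $\phi x$ and of the map $\phi:H_x\otimes\F_p\to H_{\phi x}\otimes\F_p$. The states form a transitive $\Gamma$-set with at most $\Sigma$ elements. If $\psi y=x$, then the states over $y$ are the maps $\psi^{-1}\gamma$ with $\gamma\in\overline\Gamma_x$. Taking $\lambda'=\psi\lambda_y$, we see that the event in the proposition is given by at most a proportion $4h^3/p$ of the states.

The random walk induces a symmetric Markov chain on the states. Its square has one communicating class or two of equal size, and its nonzero transition probabilities are at least $c$. By Cheeger's inequality, its spectral gap on each class is at least $c/\Sigma^2$. This gives the estimate.
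\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $d\leq(\log n)^a$ and put $P=\exp((\log n)^{1/3})$. Uniformly in $d$, the numbers $\nu$, $h$ and $2^{gd}$ are $P^{o(1)}$. For large $n$, Lemma \ref{good} and Chebyshev's estimate show that each orbit $\cO$ as above has a good prime $p\in[P,2P]$. For this prime we have
\[\log\Sigma\leq C(\log n)^{2a+1/3}=o(\log n).\]

Let $x$ be bounding and apply Proposition \ref{modp} to the reduction of $\lambda_x$. By (\ref{order}), the probability that $x$ defines a covering of $M_n$ with $b_1>0$ is at most $P^{-1+o(1)}$. There are only $P^{o(1)}$ subgroups of index at most $(\log n)^a$, so the sum of these probabilities tends to zero.
\end{proof}

For Theorem \ref{thm2} we need a lower bound for the angle between the two Lagrangian subspaces. Its constants may depend on the covering.

\begin{corollary}\label{angle}
For $\cO$ as above and $\eta>0$ there are $m\geq 1$ and $\delta>0$ with the following property. Let $x\in\cO$, and let $w\neq 0$ lie in the top exterior power of a Lagrangian subspace of $H_x\otimes\R$. Then
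\[\PP\bigl(\phi_mx\text{ is bounding and }|\lambda_{\phi_mx}\wedge\phi_mw|\leq\delta\|\phi_mw\|\bigr)\leq\eta.\]
\end{corollary}
\begin{proof}
Let $W_x\subset\bigwedge^hH_x$ be the lattice generated by $\cL_x$. Choose a good prime $p>16h^3/\eta$ which does not divide the index of $W_x$ in its saturation. This index is the same for all $x\in\cO$. Then choose $m$ so that the bound in Proposition \ref{modp} is at most $\eta$.

By Lemma \ref{transverse}, the real linear functional $\lambda\mapsto\lambda\wedge w$ on $W_x$ is not zero. Its kernel is therefore contained in the kernel of a surjective homomorphism $\ell:W_x\to\Z$. The exterior product is a unimodular pairing on $\bigwedge^hH_x$. By the choice of $p$, the reduction of $\ell$ has the form $\lambda\mapsto\lambda\wedge w'$ with $w'\in\bigwedge^hH_x\otimes\F_p$. Proposition \ref{modp} for $w'$ now gives the assertion with $\delta=0$.

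The random variable $\phi_m$ takes finitely many values. Hence the assertion holds with some $\delta>0$ on a neighborhood of each Lagrangian subspace. The Lagrangian Grassmannian is compact and $\cO$ is finite, so one $\delta$ works for all of them.
\end{proof}

\section{Quasi-Fuchsian manifolds}\label{quasi}

This section contains the proof of Theorem \ref{thm3} and its translation to deep finite coverings.

The space $\cH$ is the quotient of the closed $L^2$-forms of degree one by the closure of the differentials of compactly supported functions. For $Y\in\T(S)$, each class has a harmonic representative $b\,dz+a\,d\bar z$, and its squared norm is $2\int(|a|^2+|b|^2)$. Here and below, integrals in a complex coordinate refer to Euclidean area. The Hermitian form $i\int\xi\wedge\bar\xi$ does not depend on $Y$. For $\alpha\in\cH_Y^{0,1}$ and $\xi=\alpha+Z\alpha\in\cH_X^{0,1}$ we thus have
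\begin{equation}\label{twonorms}
\|\xi\|_X^2=\|\alpha\|_Y^2-\|Z\alpha\|_Y^2,\qquad\|\xi\|_Y^2=\|\alpha\|_Y^2+\|Z\alpha\|_Y^2.
\end{equation}
The von Neumann dimension of $\cH_Y^{0,1}$ is $g-1$, and $0\leq s\leq d_\T(X,Y)$.

Let $\Omega$ and $\Omega'$ be the components of the domain of discontinuity of $Q(X,Y)$ which cover $Y$ and $\overline X$. We assume that $\infty$ is a limit point. Let $F$ be a conformal map from $\Omega$ to the unit disc, and let $q$ be the quadratic differential on $Y$ given by the Schwarzian derivative of $F^{-1}$. We use the following facts from \cite{KS08,S13}, in the normalization of Section 3 of \cite{BBB19}.

\begin{theorem}\label{renormalized}
The derivative of $Y\mapsto V_R(X,Y)$ in the direction of a Beltrami differential $\beta$ equals $\re\int_Yq\beta$. The difference between $V_R(X,Y)$ and the volume of the convex core of $Q(X,Y)$ is bounded in terms of $g$.
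\end{theorem}

We first describe $Z$ by a singular integral. Let $\alpha=a\,d\bar z\in\cH_Y^{0,1}$, extend $a$ by zero outside $\Omega$, and let
\[b(z)=-\frac1\pi\,{\rm p.v.}\int_\Omega\frac{a(w)}{(z-w)^2}\]
be its Beurling transform.

\begin{lemma}\label{beurling}
We have $Z\alpha=b\,dz|_\Omega$ and $\|\alpha\|_Y^2-\|Z\alpha\|_Y^2=2\int_{\Omega'}|b|^2$.
\end{lemma}
\begin{proof}
The Beurling transform is the unitary operator on $L^2(\C)$ which maps $\bar\partial f$ to $\partial f$. Hence $\theta=b\,dz+a\,d\bar z$ is an $L^2$-limit of forms $df_j$ with $f_j\in C_c^\infty(\C)$. On $\Omega\cup\Omega'$ we have $\bar\partial b=\partial a=0$.

The markings lift to an equivariant diffeomorphism $\varrho:\Omega\to\Omega'$ of bounded dilatation which extends to the identity of the limit set. The function $f_j-f_j\circ\varrho$ has finite energy on $\Omega$ and extends continuously by zero to the boundary. Its differential is therefore trivial in $\cH$. Thus the restrictions of $\theta$ to $\Omega$ and to $\Omega'$ define the same class. The second restriction is holomorphic on the covering of $\overline X$, so this class lies in $\cH_X^{0,1}$. This proves the first formula. The second follows from unitarity, because the limit set has area zero.
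\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
We begin with the first identity. The Beurling transform of an antiholomorphic function on the unit disc vanishes on the disc. Transplanting this fact with $F$, we obtain as in \cite{BS51} that $b(z)=\int_\Omega l(z,w)a(w)$ for $z\in\Omega$, where
\[l(z,w)=\frac1\pi\Bigl(\frac{F'(z)F'(w)}{(F(z)-F(w))^2}-\frac{1}{(z-w)^2}\Bigr).\]
This kernel is holomorphic and square integrable in $w$. Its value $l(z,z)$ is $1/6\pi$ times the Schwarzian derivative of $F$. Thus $l(z,z)dz^2=-q/6\pi$.

Fix $X$ and put $\Phi(Y)=\tr_\Pi\log\cosh s(X,Y)$. Let $G_Y$ be the positive operator on the fixed Hilbert space $\cH_X^{0,1}$ which represents the form
\[\xi\mapsto\|\alpha\|_Y^2=\tfrac12\bigl(\|\xi\|_X^2+\|\xi\|_Y^2\bigr).\]
By (\ref{twonorms}), it is conjugate to $\cosh^2s$, and so $2\Phi(Y)=\tr_\Pi\log G_Y$.

Deform $Y$ to the structure $Y_t$ in which $dz+t\beta\,d\bar z$ is of type $(1,0)$. The change of the harmonic representative affects the norm only to second order. Expanding the pointwise norm gives
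\[\|\xi\|_{Y_t}^2=\|\xi\|_Y^2-8t\re\int_\Omega\beta\,b\,\bar a+O(t^2)\|\xi\|_Y^2.\]
Therefore $2\dot\Phi=\tr_\Pi(G_Y^{-1}\dot G_Y)$ is the trace of the form $-4\re\int\beta b\bar a$ with respect to the form $2\int|a|^2$. Let $a_k$ be an orthonormal basis of the antiholomorphic functions in $L^2(\Omega)$, with transforms $b_k$. Then $\sum_kb_k(z)\overline{a_k(z)}=l(z,z)$, and hence
\[\dot\Phi=-\re\int_{\Omega/\Pi}\beta\sum_kb_k\overline{a_k}=\frac{1}{6\pi}\re\int_Yq\beta.\]
Both $\Phi$ and $V_R(X,\cdot)$ vanish at $X$. The first identity now follows from Theorem \ref{renormalized}.

We turn to the second identity. Lemma \ref{beurling} shows that $1/\cosh^2s=1-Z^*Z=W^*W$, where $W$ is the operator $a\mapsto b|_{\Omega'}$. Its integral kernel is holomorphic in $w$, so it annihilates the orthogonal complement of the antiholomorphic functions. Consequently
\begin{equation}\label{liouville}
\tr_\Pi\frac{1}{\cosh^2s}=\frac{1}{\pi^2}\int_{(\Omega\times\Omega')/\Pi}\frac{1}{|z-w|^4}.
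\end{equation}

Let $P_z(\zeta,t)=\pi^{-1}t^2(|\zeta-z|^2+t^2)^{-2}$ be the Poisson kernel of the upper half space. Then $u=\int_\Omega P_z$ and $1-u=\int_{\Omega'}P_w$. Hence
\[\nabla u=(1-u)\nabla u-u\nabla(1-u)=\int_{\Omega\times\Omega'}\Xi_{z,w},\qquad\Xi_{z,w}=P_w\nabla P_z-P_z\nabla P_w.\]
Since $|\nabla P_z|=2P_z$, the integral of $|\Xi_{z,w}|$ over $\Omega\times\Omega'$ is a bounded function on $\HH^3$.

Let $f$ be a Lipschitz function on $Q=Q(X,Y)$ which outside a compact set equals $0$ in the end of $\overline X$ and $1$ in the end of $Y$. We claim that its lift satisfies
\begin{equation}\label{flux}
\int_{\HH^3}\langle\Xi_{z,w},\nabla f\rangle=\frac{2}{\pi|z-w|^4}\qquad(z\in\Omega,\ w\in\Omega').
\end{equation}
The field $|z-w|^4\Xi_{z,w}$ depends equivariantly on $(z,w)$ under all isometries, so we may move $w$ to $0$ and $z$ to $\infty$. Use spherical coordinates with radius $\rho$ and angle $\vartheta$ from the vertical axis. The field becomes $4\pi^{-2}\cos^4\vartheta\,\nabla\log\rho$, and its pairing with $\nabla f$ is
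\[\frac{4}{\pi^2}\int_{\rm hemisphere}\cos^3\vartheta\int_0^\infty\frac{\partial f}{\partial\rho}\,d\rho=\frac{4}{\pi^2}\cdot\frac\pi2.\]
This proves (\ref{flux}).

Integrate (\ref{flux}) over $(\Omega\times\Omega')/\Pi$ and use Fubini's theorem and (\ref{liouville}). We obtain
\[\int_Q\langle\nabla u,\nabla f\rangle=2\pi\tr_\Pi\frac{1}{\cosh^2s}.\]
At distance $t$ from the convex core, $u-f$ and $\nabla u$ are $O(e^{-2t})$, while the level surface has area $O(e^{2t})$. Green's formula yields $\int_Q\langle\nabla u,\nabla(u-f)\rangle=0$, which completes the proof.
\end{proof}

The last step also shows that $\int|\nabla u|^2\leq\int|\nabla f|^2$. Suppose that the two boundary components of the convex core have distance $\ell>0$. Take for $f$ the distance from the end of $\overline X$, divided by $\ell$ and truncated at $1$. This is the analog of the test function in Section 4 of \cite{BGH}. By Theorem \ref{renormalized} and the first identity, the volume of the core is at most $6\pi(g-1)d_\T(X,Y)+C$. We conclude that
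\begin{equation}\label{energy}
\tr_\Pi\frac{1}{\cosh^2s(X,Y)}\leq\frac{C(d_\T(X,Y)+1)}{\ell^2}.
\end{equation}

Now let $\cO$ be any $\Gamma$-orbit of subgroups of index $d$. The disjoint union $S_\cO$ of the surfaces $S_x$ $(x\in\cO)$ covers $S$ with degree
\[D=d|\cO|.\]
The group $\Gamma$ acts linearly on the symplectic vector space $H_\cO=\bigoplus_{x\in\cO}H_x\otimes\R$, whose Lagrangian subspaces have dimension at most $gD$. The identity map from $(H_\cO,\|\ \|_X)$ to $(H_\cO,\|\ \|_Y)$ has singular values $e^{\pm s_i}$ with $s_i=s_i(X,Y)\geq 0$. The numbers $\tanh s_i$ are the singular values of the finite dimensional analog of $Z$.

The following is the usual approximation of $L^2$-spectral measures.

\begin{lemma}\label{approx}
Let $X,Y\in\T(S)$, let $\chi:[0,\infty)\to\R$ be continuous and let $\epsilon>0$. If $r$ is sufficiently large, then every $r$-deep orbit satisfies
\[\Bigl|\frac1D\sum_i\chi(s_i(X,Y))-\tr_\Pi\chi(s(X,Y))\Bigr|\leq\epsilon.\]
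\end{lemma}
\begin{proof}
Represent $X,Y$ by metrics on $S$. On $1$-forms let $P_Y$ be the projection onto the $Y$-harmonic forms, let $P_X$ be the projection onto the $X$-antiholomorphic forms, and let $\Theta$ be the bundle map with $\langle\cdot,\cdot\rangle_Y=\langle\Theta\cdot,\cdot\rangle_X$. By (\ref{twonorms}), for $k\geq 0$ the trace of $(P_X\Theta P_Y)^kP_X$ on $S_\cO$ is $\sum_i\cosh^k(2s_i)$. On the universal covering it is $\tr_\Pi\cosh^k(2s)$. All spectra lie in $[0,d_\T(X,Y)]$, so it suffices to compare these traces.

Replace each harmonic projection by the heat operator $e^{-t\Delta}$ of the respective metric. The trace on $S_\cO$ of the resulting product, divided by $D$, has the form $\sum_{\gamma\in\Pi}f_\cO(\gamma)k_\gamma$. Here $f_\cO(\gamma)$ is the proportion of the groups in $\cO$ which contain $\gamma$. The numbers $k_\gamma$ do not depend on $\cO$, they are absolutely summable by Gaussian decay, and $k_1$ is the von Neumann trace. Hence these normalized traces converge to $k_1$ as $r\to\infty$.

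The error caused by the replacement is at most a constant times $D^{-1}(\tr e^{-t\Delta}-b_1(S_\cO))$, summed over the two metrics. Since $b_1(S_\cO)\geq(2g-2)D$, its upper limit for $r\to\infty$ is at most a constant times $\tr_\Pi e^{-t\Delta}-(2g-2)$. The same bound holds for the error on the universal covering, and it tends to zero as $t\to\infty$.
\end{proof}

\section{Typical segments}\label{typical}

For $\phi\in\Gamma$ write $|\phi|=d_\T(o,\phi o)$. Its singular values on $H_\cO$ are $e^{\pm s_i(\phi)}$, where $s_i(\phi)=s_i(o,\phi^{-1}o)$ is arranged in decreasing order. For a Lagrangian subspace $\Lambda\subset H_\cO$, let $w_\Lambda$ be a generator of its top exterior power and put
\[J(\phi,\Lambda)=\log\frac{\|\phi w_\Lambda\|}{\|w_\Lambda\|},\qquad\sigma(\phi)=\sum_is_i(\phi).\]
Then $|J(\phi,\Lambda)|\leq\sigma(\phi)\leq gD|\phi|$ and $J(\psi\phi,\Lambda)=J(\psi,\phi\Lambda)+J(\phi,\Lambda)$.

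We aim to show that the upper bound for $J$ can almost be attained after inserting a piece from a finite list. It is essential that this list does not depend on the covering.

\begin{proposition}\label{pieces}
For every $\epsilon>0$ there are numbers $m,r,C_\epsilon$ and a subset $B$ of the support of $\mu^{*m}$ with the following property. Let $\cO$ be $r$-deep, let $\Lambda\subset H_\cO$ be Lagrangian and let $\psi\in\Gamma$. Then some $b\in B$ satisfies
\[J(\psi b,\Lambda)\geq\sigma(\psi)-\epsilon D|\psi|-C_\epsilon D.\]
\end{proposition}

We need two lemmas. For $X,Y\in\T(S)$ define the \emph{defect}
\[{\rm def}_\Lambda(X,Y)=\sum_is_i(X,Y)-\log\frac{\|w_\Lambda\|_Y}{\|w_\Lambda\|_X}\geq 0.\]
By (\ref{lipschitz}), it is $2gD$-Lipschitz in each variable. The first lemma is a version of the observation of Kontsevich and Forni \cite{K97,F02} that the Laplacian of $\log\|w_\Lambda\|$ does not depend on $\Lambda$.

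\begin{lemma}\label{mean}
The mean value of ${\rm def}_\Lambda(X,\cdot)$ over any circle with center $X$ in a Teichm\"uller disc is at most $gD$.
\end{lemma}
\begin{proof}
Let $\xi_k$ be a basis of $\Lambda$ with exterior product $w_\Lambda$, and let $\omega_j$ be a basis of the $Y$-holomorphic forms on $S_\cO$. Up to a factor which only depends on the dimension,
\[\|w_\Lambda\|_Y=\Bigl|\det\Bigl(\int_{\xi_k}\omega_j\Bigr)\Bigr|\cdot\det\Bigl(i\int\omega_j\wedge\overline{\omega_k}\Bigr)^{-1/2}.\]
This is checked in an orthonormal symplectic basis adapted to $\Lambda$.

Choose the $\omega_j$ so that the $(1,0)$-components of their classes with respect to $X$ form a fixed orthonormal basis. Then these classes depend holomorphically on $Y$, and the second determinant equals $\prod_i\cosh^{-2}s_i(X,Y)$. Hence the function
\[Y\mapsto\log\|w_\Lambda\|_Y-\sum_i\log\cosh s_i(X,Y)\]
is harmonic on the disc, and its mean value over the circle is $\log\|w_\Lambda\|_X$. It remains to note that $t-\log\cosh t\leq\log 2$.
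\end{proof}

\begin{lemma}\label{select}
For each sufficiently large $\rho$ there are a number $m$ and a subset $B$ of the support of $\mu^{*m}$ with the following properties, where $C$ does not depend on $\rho$.
\begin{enumerate}
\item $\tr_\Pi\cosh^{-2}s(o,b^{-1}o)\leq C/\rho$ for all $b\in B$.
\item For each orbit $\cO$ and any two Lagrangian subspaces $\Lambda,\Lambda'\subset H_\cO$ there is some $b\in B$ with
\[J(b,\Lambda)\geq\sigma(b)-CD\quad\text{and}\quad J(b^{-1},\Lambda')\geq\sigma(b)-CD.\]
\end{enumerate}
\end{lemma}
\begin{proof}
Fix a Teichm\"uller disc whose stabilizer in $\Mod(S)$ acts on it as a lattice, for instance the disc of a square tiled surface. Let $G$ be a torsion free subgroup of finite index in the stabilizer which consists of words of even length in the support of $\mu$. Let $\mathcal F$ be a fundamental domain for $G$, and let $\mathcal F_0\subset\mathcal F$ be a compact set which contains nine tenths of its area.

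Choose a unit tangent vector over $\mathcal F$ at random with respect to the Liouville measure. Let $[X,Y]$ be the geodesic segment of length $\rho$ with this initial vector, and let $b\in G$ be such that $bY\in\mathcal F$. The Liouville measure is invariant under the geodesic flow and under reversal of direction. Therefore $(bY,bX)$ has the same distribution as $(X,Y)$. Consider the following three conditions.
\begin{enumerate}
\item[(a)] The points $X$ and $bY$ lie in $\mathcal F_0$.
\item[(b)] At least half of $[X,Y]$ lies in $G\mathcal F_0$.
\item[(c)] ${\rm def}_\Lambda(X,Y)\leq 10gD$ and ${\rm def}_{\Lambda'}(bY,bX)\leq 10gD$.
\end{enumerate}
By Markov's inequality and Lemma \ref{mean}, each of them fails with probability at most $1/5$. Hence some segment satisfies all three.

Only finitely many $b\in G$ arise from segments with (a) and (b). Since $\mu$ is symmetric, we can write them as words of the same even length $m$. Let $B\subset\Gamma$ consist of the lifts given by these words. By (a), the points $X,Y,bY,bX$ are at bounded distance from $o,b^{-1}o,o,bo$. Part (2) thus follows from (c) and the Lipschitz property of the defect.

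For part (1) we use two known results. First, if a Teichm\"uller segment of length $\rho$ spends half of its time in a fixed thick part, then the shortest curves at its endpoints have distance at least $c\rho-C$ in the curve complex (Section 3 of \cite{DDM14}). Second, the distance between the boundary components of the convex core of $Q(X',Y')$ is bounded from below by an increasing affine function of the distance in the curve complex between the shortest curves on $X'$ and $Y'$, and this function only depends on $g$ (Section 4 of \cite{BB11}). By (a) and (b), for $b\in B$ the boundary components of the core of $Q(o,b^{-1}o)$ therefore have distance at least $c\rho-C$. As $|b|\leq\rho+C$, part (1) follows from (\ref{energy}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{pieces}]
Let $\eta>0$ be small. By part (1) of Lemma \ref{select} and by Lemma \ref{approx}, we can choose first $\rho$ and then $r$ so that for each $r$-deep orbit and each $b\in B$, at most $\eta D$ of the numbers $s_i(b)$ are smaller than $1/\eta$.

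By the Cartan decomposition of the symplectic group, there is a Lagrangian subspace $\Lambda'$ which is invariant under $\psi^*\psi$ and on which $\psi$ has the singular values $e^{-s_i(\psi)}$. On its Hodge orthogonal complement $\Lambda''$ the singular values are $e^{s_i(\psi)}$. Let $b\in B$ be given by Lemma \ref{select} for $\Lambda$ and $\Lambda'$.

Suppose that exactly $k$ singular values of $b|_\Lambda$ are smaller than $2$. The $i$-th singular value of $b|_\Lambda$ is at most $e^{s_i(b)}$, and hence
\[\sigma(b)-CD\leq J(b,\Lambda)\leq\sigma(b)-(k-\eta D)/\eta+k\log 2.\]
Since $k\leq gD$, we get $k\leq C\eta D$. The same applies to $b^{-1}|_{\Lambda'}$. Thus for an integer $l\leq C\eta D$ there are subspaces $E\subset b\Lambda$ and $E'\subset\Lambda'$ of codimension at most $l$ with
\[\|b^{-1}\xi\|\leq\tfrac12\|\xi\|\quad(\xi\in E),\qquad\|b^{-1}\xi'\|\geq 2\|\xi'\|\quad(\xi'\in E').\]
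The operator norm of $b^{-1}$ is at most $e^{|b|}$. It follows that each unit vector in $E$ has distance at least $\delta=e^{-|b|}/2$ from $E'$.

Let $E_0\subset E$ consist of the vectors whose orthogonal projection to $\Lambda'$ lies in $E'$. It has codimension at most $2l$ in $b\Lambda$. On $E_0$, the orthogonal projection to $\Lambda''$ multiplies lengths by at least $\delta$, and this projection does not increase $\|\psi\xi\|$. By the minimax principle, for $i\leq\dim\Lambda-2l$ the $i$-th singular value of $\psi|_{b\Lambda}$ is at least $\delta\exp s_{i+2l}(\psi)$. The remaining ones are at least $e^{-|\psi|}$. Therefore
\[J(\psi,b\Lambda)\geq\sigma(\psi)-4l|\psi|-gD\log(1/\delta).\]
We also have $J(b,\Lambda)\geq-gD|b|$. Since $B$ is finite, the proposition follows once $4C\eta\leq\epsilon$.
\end{proof}

\section{Random Heegaard splittings}\label{random}

In this final section we prove Theorem \ref{thm2}. We use the law of large numbers of Viaggi (Theorems 1 and 2 of \cite{V21}).

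\begin{theorem}\label{viaggi}
There is a number $v=v(\mu)>0$ such that both $\vol(M_n)/n$ and $1/n$ times the volume of the convex core of $Q(o,\phi_no)$ converge to $v$ in probability.
\end{theorem}

Put $\tau=v/6\pi$. We have $0\leq t-\log\cosh t\leq\log 2$ for $t\geq0$, and $|\phi_R|\leq CR$. Theorems \ref{thm3}, \ref{renormalized} and \ref{viaggi} and the symmetry of $\mu$ thus give $\E\tr_\Pi s(o,\phi_R^{-1}o)=\tau R+o(R)$. Since $\phi_R$ takes finitely many values, Lemma \ref{approx} shows that
\begin{equation}\label{norms}
\lim_{r\to\infty}\frac{\E\,\sigma(\phi_R)}{D}=\tau R+o(R),
\end{equation}
where for fixed $R$ the limit is uniform over all $r$-deep orbits.

In (\ref{norms}) the length of the walk is fixed and the covering becomes deep. Theorem \ref{thm2} concerns the opposite order of limits. The next proposition allows us to exchange them.

\begin{proposition}\label{uniform}
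For every $\epsilon>0$ there are numbers $R,r$ such that for each $r$-deep orbit $\cO$ and each Lagrangian subspace $\Lambda\subset H_\cO$,
\[(\tau-\epsilon)DR\leq\E\,J(\phi_R,\Lambda)\leq(\tau+\epsilon)DR.\]
\end{proposition}
\begin{proof}
By (\ref{norms}), the upper bound holds for every large $R$ if $r$ is large enough. For the lower bound put
\[a_\cO(R)=\frac1D\inf_\Lambda\E\,J(\phi_R,\Lambda),\qquad a(R)=\lim_{r\to\infty}\inf\{a_\cO(R)\mid\cO\text{ is $r$-deep}\}.\]
These sequences are superadditive, and their absolute values are at most $CR$. Hence $a(R)/R$ converges to a number $a_\infty$. It suffices to show that $a_\infty\geq\tau$.

Let $\eta>0$, and let $m,r,C_\eta,B$ be given by Proposition \ref{pieces} for $\eta$. There is a number $p_0>0$ with $\PP(\phi_m=b)\geq p_0$ for all $b\in B$. Let $R>m$ be a multiple of a number $R_0$. For an $r$-deep orbit $\cO$ and a Lagrangian subspace $\Lambda$ write
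\[I=J(\phi_R,\Lambda)/D,\qquad\theta=a_\cO(R_0)R/R_0.\]

The random variable $I$ is a sum of $R/R_0$ increments of size at most $CR_0$. The conditional expectation of each increment, given the earlier steps, is at least $a_\cO(R_0)$. By orthogonality of martingale differences,
\[\E(\theta-I)^+\leq C\sqrt{RR_0}.\]
On the other hand, write $\phi_R=\psi\phi_m$ with $\psi$ independent of $\phi_m$. Given $\psi$, with probability at least $p_0$ the element $\phi_m$ is the piece provided by Proposition \ref{pieces}. Since $|\psi|\leq CR$, this yields
\[\E(I-\theta)^+\geq p_0\Bigl(\frac{\E\,\sigma(\phi_{R-m})}{D}-C\eta R-C_\eta-\theta\Bigr).\]
Now $\E I=\theta+\E(I-\theta)^+-\E(\theta-I)^+$, and $\Lambda$ was arbitrary. Hence
\[a_\cO(R)\geq(1-p_0)\theta+p_0\Bigl(\frac{\E\,\sigma(\phi_{R-m})}{D}-C\eta R-C_\eta\Bigr)-C\sqrt{RR_0}.\]

Divide by $R$, and let first the depth, then $R$ and finally $R_0$ tend to infinity. By (\ref{norms}) we obtain
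\[a_\infty\geq(1-p_0)a_\infty+p_0(\tau-C\eta).\]
Thus $a_\infty\geq\tau-C\eta$. As $\eta$ was arbitrary, this proves the proposition.
\end{proof}

Let $\cO$ be an orbit which contains a bounding subgroup $x$. The Markov chain $\phi_nx$ on $\cO$ is symmetric and irreducible. It is also aperiodic. Otherwise there would be a nontrivial homomorphism $\Gamma\to\Z/2\Z$ which vanishes on $\Gamma_x$. But $\Gamma_x$ contains the twist about a nonseparating meridian, and the conjugates of this twist generate $\Gamma$. Hence the distribution of $\phi_nx$ converges to the uniform distribution on $\cO$.

\begin{proof}[Proof of part (1) of Theorem \ref{thm2}]
Let $\epsilon'>0$, and let $R,r$ be as in Proposition \ref{uniform} for $\epsilon'$. There are finitely many subgroups of bounded index, so it is enough to consider a single bounding subgroup $x$ with an $r$-deep orbit $\cO$. Let now $d$ denote its index.

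For $y\in\cO$ let $j^-(y)$ and $j^+(y)$ be the infimum and the supremum of $\E\,J(\phi_R,\Lambda)$ over the Lagrangian subspaces $\Lambda$ of $H_y\otimes\R$, with $J$ defined by the same formula as before. A direct sum of such subspaces, one for each $y$, is Lagrangian in $H_\cO$, and $J$ is additive. By Proposition \ref{uniform}, the averages of $j^-$ and of $j^+$ over $\cO$ lie between $(\tau-\epsilon')dR$ and $(\tau+\epsilon')dR$.

The increments of the sequence $k\mapsto\log\|\phi_{kR}\lambda_x\|$ are bounded. Their conditional expectations lie between $j^-(\phi_{kR}x)$ and $j^+(\phi_{kR}x)$. The laws of large numbers for martingales and for finite Markov chains show that with probability tending to one,
\[\bigl|\log\|\phi_n\lambda_x\|-\tau dn\bigr|\leq 2\epsilon'dn.\]

Let $\eta>0$ and apply Corollary \ref{angle} to the last $m$ steps of the walk. By (\ref{order}), the following holds outside an event of probability at most $\eta$. If $x$ defines a covering $M'$ of $M_n$, then
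\[\delta\|\phi_n\lambda_x\|\leq|H_1(M',\Z)|\leq C^h\|\phi_n\lambda_x\|.\]
The number $\delta$ does not depend on $n$, and $\eta$ was arbitrary. Thus with probability tending to one, either $x$ defines no covering or $\log|H_1(M',\Z)|$ differs from $\tau dn$ by at most $3\epsilon'dn$. By Theorem \ref{viaggi}, the quotient $\vol(M')/dn=\vol(M_n)/n$ converges in probability to $v=6\pi\tau$. The choice $\epsilon'=\epsilon v/4$ completes the proof.
\end{proof}

\begin{proof}[Proof of part (2) of Theorem \ref{thm2}]
If $x$ is a bounding normal subgroup, then it defines a regular covering of $M_n$ whenever $\phi_nx=x$. The probability of this event tends to $1/|\cO|$. So we only have to find a bounding normal subgroup with an $r$-deep orbit.

We first note that for each nontrivial $\gamma\in\Pi$ there is some $\phi_\gamma\in\Gamma$ with $\phi_\gamma(\gamma)\notin K$. Write $V=P\times[0,1]$ for a planar surface $P$, so that $S$ is the double of $P$. If $\gamma$ is freely homotopic into one copy of $P$, then $\gamma\notin K$. Otherwise $\gamma$ is freely homotopic to a concatenation of essential arcs in the two copies. Its image in $P$ after $j$ twists about $\partial P$ consists of the same arcs, separated by $\pm j$-th powers of boundary curves. For large $j$ this loop is essential by Baumslag's lemma on large powers in free groups \cite{B62}.

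Let $F_g=\Pi/K$, and denote augmentation ideals by $\mathfrak I$. By the theorem of Magnus, there is a number $k$ such that for all nontrivial $\gamma$ of word length at most $r$, the image of $\phi_\gamma(\gamma)-1$ in the free abelian group $\Z[F_g]/\mathfrak I^k$ is nonzero. For a large prime $p$, these images remain nonzero modulo $p$. Let $x$ be the kernel of the homomorphism from $\Pi$ to the group of units of $\F_p[F_g]/\mathfrak I^k$. It is a bounding normal subgroup of finite index.

The group $\Gamma$ acts on $\mathcal A=\F_p[\Pi]/\mathfrak I^k$, whose dimension $q$ is bounded independently of $p$. A Dehn twist $\varphi$ acts unipotently on $\mathfrak I/\mathfrak I^2$ and hence on $\mathcal A$. For $p>q$, its powers are the $\F_p$-points of the one-parameter group $t\mapsto\sum_{i<q}\binom ti(\varphi-1)^i$. Thus the image of $\Gamma$ in ${\rm GL}(\mathcal A)$ is a group $G_p$ as in Lemma \ref{zeros}.

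The subgroup $\phi^{-1}x$ only depends on the image of $\phi$ in $G_p$. It is uniformly distributed in the orbit of $x$ if this image is uniformly distributed. The condition $\gamma\in\phi^{-1}x$ is a system of linear equations for the matrix of $\phi$, and $\phi_\gamma$ violates one of them. By Lemma \ref{zeros}, the element $\gamma$ lies in at most a proportion $q^3/p$ of the groups in the orbit. For $p\geq rq^3$ the orbit is $r$-deep.
\end{proof}

\end{document}
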